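\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathtt{err}}
\newcommand{\alg}{\mathtt{ALG}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hyp}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inj}[1]{\|#1\|_{\mathrm{inj}}}
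\newcommand{\reg}[1]{\|#1\|_{\mathrm{reg}}}
\newcommand{\fro}[1]{\|#1\|_{\mathrm{F}}}
\newcommand{\hyp}[1]{\|#1\|_{4/3\to4}}
\newcommand{\hS}{\widehat{\Sigma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{center}
  {\Large A polynomial-time and far more robust covariance estimator\\ for heavy-tailed data}\\
  \vspace{.4cm}
  {\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
  Let $Z_1,\dots,Z_n$ be independent draws from a distribution on $\R^d$ with
  covariance $\Sigma$ whose one-dimensional marginals have $k\ge4$ bounded
  moments, and suppose an adversary replaces $\eps n$ of them. Under this
  assumption alone, polynomial-time estimators of $\Sigma$ in relative operator
  norm were known only for $\eps\lesssim d^{-1/2}$. For every $\gamma>0$ we give
  a polynomial-time estimator that tolerates any $\eps\le d^{-\gamma}$ using
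  $O(d\log d+\eps^2d^{2+\gamma})$ samples, the trade-off previously known for
  subgaussian data. Its error is of order
  \[
    \sqrt{\frac{d\log n}{n}}
    +n^{\gamma}\bigg(\sqrt{\eps}+\Big(\frac{\eps d}{\sqrt n}\Big)^{\kappa}\bigg),
    \qquad \kappa=\min\Big\{\frac12,\frac{2(k-2)}{3k}\Big\}.
  \]
  We prove a low-degree lower bound that matches this rate up to the factor
  $n^\gamma$, for all $n$ when $k=4$ and for all $k\geq4$ when $n\le d^2$. The
  main tool is a theorem about arbitrary tensors: the constant-degree
  sum-of-squares relaxation of the injective norm exceeds the regularized
  injective norm by at most an arbitrarily small power of the dimension.
\end{abstract}

\section{Introduction}
\subsection{Problem formulation}\label{sec:problem}

Let $\cZ=\{Z_1,\dots,Z_n\}$ be i.i.d.\ from a mean-zero distribution $P$ on
$\R^d$ with invertible covariance $\Sigma$. We observe an
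\emph{$\eps$-contamination} $\cX$ of $\cZ$: an adversary who has seen $\cZ$
replaces at most $\eps n$ of its points by arbitrary vectors. From $\cX$ we
wish to compute, in polynomial time, a matrix $\hS$ for which
\[
  \err(\hS,\Sigma):=\norm{\Sigma^{-1/2}\hS\Sigma^{-1/2}-I}
\]
is small. Our only assumption on $P$ is the following.

\begin{definition}[Moment bounded]\label{def:moment}
  $P$ is $k$-th moment bounded by $m_k$ if
  $(\E|\ip{Z}{v}|^k)^{1/k}\le m_k(v^T\Sigma v)^{1/2}$ for every $v\in\R^d$,
  where $Z\sim P$.
\end{definition}

\citet{DuchiHaKu25} estimate $\Sigma$ under this assumption from nearly $d$
samples when $\eps\ll d^{-1/2-1/k}$. They leave open whether a polynomial-time
estimator can tolerate $\eps\gg d^{-1/2}$ using $o(d^2)$ samples. We show that
one can, for every polynomially small $\eps$. In the statements below,
$\gamma\in(0,1)$ is any fixed constant and our estimator $\alg$ runs in time
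$n^{O_\gamma(1)}$.

\begin{theorem}[Informal]\label{thm:informal-breakdown}
  Let $P$ satisfy Definition~\ref{def:moment} with $k=4$ and $m_4=O(1)$, and
  let $d$ be large. For every $\eps\le d^{-\gamma}$, a sample of size
  $n=O(d\log d+\eps^2d^{2+\gamma})$ suffices for
  $\err(\alg(\cX),\Sigma)\le1/2$ to hold with probability $1-o(1)$.
\end{theorem}

Low-degree lower bounds indicate that about $\eps^2d^2$ samples are needed in
polynomial time even for Gaussians \citep{MaoWe21,DiakonikolasHoPeTi24b}. Thus
four moments give the Gaussian trade-off between contamination and sample size,
up to $d^\gamma$. Heavy tails do affect how quickly the error decays. To
describe the decay, define
\begin{equation}\label{eq:xi}
  \xi:=\frac{\eps d}{\sqrt n}
  \qquad\text{and}\qquad
  \kappa:=\min\Big\{\frac12,\ \frac{2(k-2)}{3k}\Big\}.
\end{equation}

\begin{theorem}[Informal]\label{thm:informal-rate}
  Let $P$ satisfy Definition~\ref{def:moment} with a real $k\ge4$ and
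  $m_k=O(1)$. With probability at least $1-3e^{-\eps n}$,
  \begin{equation}\label{eq:rate}
    \err(\alg(\cX),\Sigma)\lesssim
    \sqrt{\frac{d\log n}{n}}+n^{\gamma}\big(\sqrt\eps+\xi^{\kappa}\big),
  \end{equation}
  provided the right side is below a small constant. When $\xi^\kappa$ is at
  least $\sqrt\eps$ and $\sqrt{d/n}$, an estimator with error below
  $\xi^\kappa/(12\sqrt D)$ would solve a testing problem on which polynomials
  of degree $D$ fail.
\end{theorem}

No estimator avoids the term $\sqrt{d/n}$, nor the term $\sqrt\eps$ when $k=4$.
If $n\le d^2$, then $\sqrt\eps\le\xi^\kappa$. So in the low-degree model,
\eqref{eq:rate} is the best polynomial-time rate up to $n^\gamma$ at every
sample size when $k=4$, and throughout the subquadratic regime for every
$k\ge4$. The exponent $\kappa$ rises from $1/3$ at four moments to the Gaussian
value $1/2$ at eight.

Sum-of-squares (SoS) estimators usually assume that the moment bounds of $P$
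have short SoS proofs. We obtain the proofs we need from a general fact. For a
tensor $T$, let $\inj{T}$ be its injective norm and let
$\reg{T}=\sup_t\inj{T^{\otimes t}}^{1/t}$ be its regularized injective norm.

\begin{theorem}[Informal]\label{thm:informal-tensor}
  For every $q$ and $\gamma$ there is a constant $D$ such that degree-$D$ SoS
  certifies $\inj{T}\lesssim N^{\gamma}\reg{T}$ for every
  $T\in(\R^N)^{\otimes q}$.
\end{theorem}

In other words, any bound on an injective norm that survives tensor powers has a
constant-degree SoS proof, up to $N^\gamma$.

Section~\ref{sec:algorithm} presents $\alg$. Section~\ref{sec:good} lists three
deterministic properties of a dataset, and Section~\ref{sec:analysis} shows that
$\alg$ succeeds on any contamination of a dataset that has them.
Section~\ref{sec:tensor} formalizes Theorem~\ref{thm:informal-tensor}.
Section~\ref{sec:performance} uses it to verify the three properties for moment
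bounded samples, which gives Theorem~\ref{thm:informal-breakdown}
and~\eqref{eq:rate}. Section~\ref{sec:lower} contains the lower bound.

\subsection{Related work}\label{sec:related}

If computation is free, heavy tails cost little. Following
\citet{MendelsonZh20}, \citet{AbdallaZh22} and \citet{OliveiraRi22} attain the
optimal error $\sqrt{d/n}+\eps^{1-2/k}$ with estimators that are not known to be
efficiently computable. Efficient high-dimensional robust estimation began with
\citet{DiakonikolasKaKaLiMoSt16} and \citet{LaiRaVe16}. \citet{KothariStSt18}
treat relative operator error when the moment bounds of $P$ have SoS proofs.
Such proofs exist for subgaussian \citep{DiakonikolasHoPeTi24a} and log-concave
\citep{Storozhenko26} distributions. For subgaussian data,
\citet{DiakonikolasHoPeTi24b} reach
$n=\widetilde O(d^{1+\gamma}+\eps^2d^{2+\gamma})$ in time $n^{O(1/\gamma)}$.

Under Definition~\ref{def:moment} alone, earlier guarantees stop at
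$\eps\approx d^{-1/2}$. Besides the estimator of \citet{DuchiHaKu25}, there is
the recent work of \citet{HopkinsTi26}. For even $k$ they approximate the
$2\to k$ norm of a matrix within $d^{1/4-1/(2k)}$, and they deduce error
$(\eps\sqrt d)^{1-2/k}$ from $d^{O(k)}$ samples. They ask whether a
$d^\gamma$-approximation is possible in polynomial time. A positive answer is a
by-product of Theorem~\ref{thm:informal-tensor} (Corollary~\ref{cor:2toq}),
although it would not suffice for our sample complexity.

The failure probability in Theorem~\ref{thm:informal-rate} makes it relevant to
uncontaminated data as well. For $k=4$ and failure probability $e^{-t}$, it
gives error $(\sqrt d+\sqrt t+(dt)^{1/3})/\sqrt n$ up to $n^\gamma$. For
comparison, \citet{CherapanamjeriHoKaRaTr20} obtain
$\widetilde O(d^{3/4}/\sqrt n)$ at $t\approx d$ under certifiable moment bounds.

Several of our ingredients are borrowed. The filter is standard
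\citep{DiakonikolasKa23}. Bounding sparse singular values by the trace of a high
matrix power follows \citet{DiakonikolasHoPeTi24b}, and attention to pairwise
inner products follows \citet{DuchiHaKu25}. Our Gram matrix estimate is in the
spirit of \citet{GuedonLiPaTo17} and \citet{Tikhomirov18}, and the passage to a
sparser test vector is modeled on the latter. Testing $T\otimes T$ against
identity matrices is the device of \citet{HaydenWi08}. Deleting a few points to
gain exponential confidence appears in \citet{DiakonikolasKaPe20}. The lower
bound uses the hidden-direction construction of \citet{DiakonikolasKaSt17} and
the Hermite calculation of \citet{MaoWe21}.

Our results have limits. The exponent of the running time is doubly exponential
in a power of $1/\gamma$, so the estimator of \citet{DuchiHaKu25} is far faster
where it applies. We do not reach constant $\eps$; see
\citet{BarakBrHaKeStZh12}, \citet{HarrowNaWu19} and \citet{HopkinsLi19} for
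obstacles to dimension-free certificates. We do not treat $k<4$, and we do not
claim that \eqref{eq:rate} is sharp when both $k>4$ and $n>d^2$.

\subsection{Notation}\label{sec:notation}

\paragraph{Norms and tensors}
An unadorned $\norm{\cdot}$ is the Euclidean or operator norm, and
$\norm{A}_{p\to q}=\max_{\norm{f}_p\le1}\norm{Af}_q$. Let $E_1,\dots,E_q$ be
Euclidean spaces, and write $r_a=\dim E_a$ and $R=r_1\cdots r_q$. For
$T\in E_1\otimes\cdots\otimes E_q$, we call $E_a$ the $a$-th \emph{leg} and set
$T(z_1,\dots,z_q)=\ip{T}{z_1\otimes\cdots\otimes z_q}$. The injective norm
$\inj T$ is the maximum of this form over unit vectors. We regard
$T^{\otimes t}$ as a tensor with $q$ legs $E_a^{\otimes t}$, and
$\reg T:=\sup_{t\ge1}\inj{T^{\otimes t}}^{1/t}$. Clearly
$\reg{T^{\otimes t}}\le\reg T^t$, and projecting a leg onto a subspace does not
increase $\reg{\cdot}$. Evaluating $T^{\otimes2}$ at the identity matrices,
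which have Frobenius norms $\sqrt{r_a}$, gives the value $\fro T^2$. Hence
\begin{equation}\label{eq:fro-reg}
  \fro T\le R^{1/4}\reg T .
\end{equation}

\paragraph{Pseudo-expectations}
A pseudo-expectation of even degree $D$ is a linear functional $\pE$ on real
polynomials of degree at most $D$ such that $\pE1=1$ and $\pE f^2\ge0$ whenever
$\deg f\le D/2$. For vector-valued polynomials $f,g$ of degree at most $D/2$,
the matrix $\pE ff^T$ is positive semidefinite and
$\pE\ip fg\le(\pE\norm f^2)^{1/2}(\pE\norm g^2)^{1/2}$.

Throughout, $n\ge2$ and $L:=\lceil5\log n\rceil$.

\section{Algorithm description}\label{sec:algorithm}

For $s\ge1$, let $\cK(D,s)$ be the set of degree-$D$ pseudo-expectations in the
variables $w\in\R^n$ and $v\in\R^d$ that satisfy
\[
  \pE[(w_i^2-w_i)f]=0,\qquad \pE\norm w^{2t}\le s^t,\qquad \pE\norm v^{2t}\le1
\]
for all $i\in[n]$, all $f$ of degree at most $D-2$, and all integers
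$1\le t\le D/2$. It contains evaluation at $(\one_S,v)$ whenever $|S|\le s$ and
$\norm v\le1$. It therefore relaxes the search for $s$ points and a direction in
which they have large variance.

\begin{algorithm}[h]
  \DontPrintSemicolon
  \caption{Robust covariance estimation ($\alg$)}\label{alg:main}
  \KwIn{Dataset $\cX=\{x_1,\dots,x_n\}$, degree $D$, budget $s$, norm threshold
    $\tau$, tolerance $\theta$}
  \KwOut{Estimate $\hS$}
  $c_i\leftarrow1$ for all $i\in[n]$\;
  \While{true}{
    $\hS\leftarrow\frac1n\sum_ic_ix_ix_i^T$\;
    $a_i\leftarrow\hS^{-1/2}x_i$ if $c_i>0$, and $a_i\leftarrow0$ otherwise\;
    \eIf{$\norm{a_i}^2>2\tau$ for some $i$}{
      $c_i\leftarrow0$ for one such $i$\label{line:norm}\;
    }{
      Find $\pE\in\cK(D,s)$ maximizing
      $\frac1n\sum_ic_i\pE\,w_i\ip{a_i}{v}^2$ to within $\theta$\label{line:sdp}\;
      $\pi_i\leftarrow\pE\,w_i\ip{a_i}{v}^2$ for all $i$\;
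      \lIf{$\frac1n\sum_ic_i\pi_i\le4\theta$}{\Return{$\hS$}}
      $c_i\leftarrow c_i\,(1-\pi_i/\max_j\pi_j)$ for all $i$\label{line:filter}\;
    }
  }
\end{algorithm}

Algorithm~\ref{alg:main} keeps a weight on each point and whitens the data by
the weighted covariance. It discards points of large norm, and otherwise
downweights points in proportion to their scores $\pi_i$. The scores are
nonnegative because $\pi_i=\pE(w_i\ip{a_i}v)^2$. Line~\ref{line:sdp} is a
semidefinite program of size $(n+d)^{O(D)}$. After reducing modulo $w_i^2=w_i$,
its feasible set is bounded and has an interior point with inverse-polynomial
margin (take the $w_i$ to be independent Bernoulli variables of small mean and
$v$ uniform on a small cube). It can therefore be solved in $(n+d)^{O(D)}$
arithmetic operations.

The filter works as long as no $\pE\in\cK(D,s)$ gives the uncontaminated points
a large total score. There are two obstacles to proving this.

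The first is that Definition~\ref{def:moment} constrains only actual vectors
$v$, and says nothing directly about pseudo-expectations.
Theorem~\ref{thm:informal-tensor} bridges this gap, because bounds on
$p\to q$ norms with $p\le q$ are preserved by tensor powers.

The second is that for $n\ll d^2$ the sample does not have bounded fourth
moments. In the direction of a typical sample point, its fourth moment is about
$d^2/n$. Even an exact fourth-moment certificate would thus require
$n\gtrsim\eps d^2$. We instead remove the diagonal and a few large entries from
the Gram matrix of the sample. What remains has a small $4/3\to4$ norm
(Lemma~\ref{lem:gram}). This matrix is indefinite and no longer corresponds to a
moment tensor, which is why we need a theorem about arbitrary tensors. We apply
it to the tensor of closed walks in the matrix (Lemma~\ref{lem:certificate}).

\section{Properties of a good dataset}\label{sec:good}

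We state the properties for a whitened dataset $\cY=\{y_1,\dots,y_n\}$; in the
application, $y_i=\Sigma^{-1/2}Z_i$. Given $\tau>0$, split the indices into
$N=\{i:\norm{y_i}^2\le\tau\}$ and $H=[n]\setminus N$. The first property says
that the points of moderate norm estimate the identity even after some weight is
removed.

\begin{definition}[Stability]\label{def:stable}
  $\cY$ is stable if $\norm{\frac1n\sum_{i\in N}c_iy_iy_i^T-I}\le\theta$ for all
  $c\in[0,1]^N$ with $\sum_{i\in N}(1-c_i)\le2s+|H|$.
\end{definition}

The set $H$ may be much larger than the budget $s$, so we cannot count its
points as outliers. The second property says that their directions are spread
out, which makes those that survive Line~\ref{line:norm} harmless.

\begin{definition}[Spread]\label{def:spread}
  $\cY$ is spread if
  $\norm{\frac\tau n\sum_{i\in H}y_iy_i^T/\norm{y_i}^2}\le\theta$.
\end{definition}

The third property bounds the scores of uncontaminated points.

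\begin{definition}[Certifiable resilience]\label{def:resilient}
  $\cY$ is certifiably resilient if
  $\frac1n\sum_{i\in N}\pE\,w_i\ip{y_i}{Av}^2\le\theta$ for all
  $\pE\in\cK(D,s)$ and all $A\in\R^{d\times d}$ with $\norm A\le1$.
\end{definition}

\begin{definition}[Good dataset]
  $\cY$ is $(D,s,\tau,\theta)$-good if it satisfies
  Definitions~\ref{def:stable}--\ref{def:resilient} with these parameters.
\end{definition}

\section{Analysis of \texorpdfstring{$\alg$}{ALG} for contaminated good data}
\label{sec:analysis}

\begin{theorem}\label{thm:filter}
  Let $\cY$ be $(D,s,\tau,\theta)$-good with $0<\theta\le1/20$, and suppose
  $x_i=\Sigma^{1/2}y_i$ for all but at most $s$ indices $i$. Then $\alg$ stops
  within $n$ iterations, and its output satisfies
  \[
    (1-\theta)\Sigma\preceq\hS\preceq\frac{1+\theta}{1-7\theta}\Sigma .
  \]
  In particular, $\err(\hS,\Sigma)\le13\theta$.
\end{theorem}

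\begin{proof}
  Let $B=\{i:x_i\ne\Sigma^{1/2}y_i\}$, $G=N\setminus B$, and
  $S=\Sigma^{-1/2}\hS\Sigma^{-1/2}$. We claim that
  \begin{equation}\label{eq:invariant}
    \sum_{i\in G}(1-c_i)\le\sum_{i\notin G}(1-c_i)
  \end{equation}
  at the start of every iteration. This is true initially. Whenever it holds,
  the left side is at most $s+|H|$. Stability, applied to the weights
  $c_i\one\{i\in G\}$, then gives
  \begin{equation}\label{eq:good-part}
    (1-\theta)I\preceq\frac1n\sum_{i\in G}c_iy_iy_i^T\preceq(1+\theta)I .
  \end{equation}
  Hence $S\succeq(1-\theta)I$, so $\hS$ is invertible and
  $\norm{\Sigma^{1/2}\hS^{-1/2}}^2\le2$.

  It follows that $\norm{a_i}^2\le2\tau$ for $i\in G$, so Line~\ref{line:norm}
  preserves \eqref{eq:invariant}. For $i\in G$ with $c_i>0$ we also have
  $\ip{a_i}v=\ip{y_i}{\Sigma^{1/2}\hS^{-1/2}v}$, so certifiable resilience gives
  $\frac1n\sum_{i\in G}c_i\pi_i\le2\theta$. Line~\ref{line:filter} runs only if
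  the sum over all $i$ exceeds $4\theta$. It therefore removes more weight
  outside $G$ than inside, and \eqref{eq:invariant} persists. Each iteration but
  the last sets a positive weight to zero, and by \eqref{eq:good-part} some
  weight stays positive. This bounds the number of iterations and proves the
  lower bound on $\hS$.

  At termination, the optimum in Line~\ref{line:sdp} is at most $5\theta$.
  Evaluation at $(\one_B,v)$ is feasible for every unit $v$, so
  $\frac1n\sum_{i\in B}c_ix_ix_i^T\preceq5\theta\hS$. Every $i\in H\setminus B$
  with $c_i>0$ has $y_i^TS^{-1}y_i=\norm{a_i}^2\le2\tau$, and so
  $\norm{y_i}^2\le2\tau\norm S$. Since $\cY$ is spread,
  $\frac1n\sum_{i\in H\setminus B}c_iy_iy_i^T\preceq2\theta\norm SI$. Adding the
  contributions of $G$, $B$ and $H\setminus B$ gives
  $\norm S\le1+\theta+5\theta\norm S+2\theta\norm S$, which is the upper bound.
\end{proof}

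\section{Certificates from tensor powers}\label{sec:tensor}

Call $(T,z_1,\dots,z_q,\pE)$ \emph{$D$-admissible} if
$T\in E_1\otimes\cdots\otimes E_q$ and, for some integer $e\ge1$, each $z_a$ is
an $E_a$-valued polynomial of degree at most $e$ and $\pE$ is a
pseudo-expectation of degree at least $De$.

\begin{theorem}\label{thm:tensor}
  For every $q\ge2$ and $\delta>0$ there are constants $C$, $p$ and $D$ such
  that every $D$-admissible tuple satisfies
  \[
    \pE\,T(z_1,\dots,z_q)\le
    C\,R^{\delta}\,\reg T\prod_{a=1}^q\big(\pE\norm{z_a}^{2p}\big)^{1/(2p)} .
  \]
\end{theorem}

The proof interpolates between two inequalities. At one end, Cauchy--Schwarz
bounds $\pE\,T$ by $\fro T$ times the Frobenius norm of the pseudo-moment tensor.
If the $z_a$ are as spread out as random unit vectors, the latter is about
$R^{-1/4}$, and \eqref{eq:fro-reg} finishes the proof. At the other end is the
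theorem, which assumes no spread at all. We pass from the first to the second in
small steps, changing one leg at a time.

\subsection{Analysis of one leg}

For an $E$-valued polynomial $z$, a parameter $\beta\in[0,1]$, and a power of
two $p$, define
\[
  [z]_{\beta,p}:=\max_{\Pi}
  \bigg(\frac{\pE\norm{\Pi z^{\otimes p}}^2}{(\rank\Pi)^{\beta/2}}\bigg)^{1/(2p)},
\]
where $\Pi$ ranges over the nonzero orthogonal projections of $E^{\otimes p}$.
Thus $[z]_{0,p}=(\pE\norm z^{2p})^{1/(2p)}$. For $\beta>0$, the quantity is
smaller when $z^{\otimes p}$ puts little mass on every subspace of low dimension.
For powers of two $p,t$ and any orthogonal projection $\Pi$ of $E$,
\begin{equation}\label{eq:facts}
  \begin{gathered}
    [z]_{\beta,p}\le[z]_{\beta,2p},\qquad
    [z^{\otimes t}]_{\beta,p}=[z]_{\beta,tp}^t,\\
    [\Pi z]_{\beta,p}\le[z]_{\beta,p},\qquad
    [z]_{0,p}\le(\dim E)^{\beta/4}[z]_{\beta,p},
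  \end{gathered}
\end{equation}
whenever the degree of $\pE$ is large enough for both sides to be defined. The
first follows by taking the tensor square of the maximizing projection and using
$\pE f^2\ge(\pE f)^2$. The second is the definition. For the third, the maximum
of $\pE\norm{\Pi'z^{\otimes p}}^2$ over projections $\Pi'$ of rank $r$ is the sum
of the $r$ largest eigenvalues of $\pE\,z^{\otimes p}(z^{\otimes p})^T$, and
compressing this matrix does not increase them. For the fourth, take the identity
projection.

Fix $q\ge2$ and a step size $h$ with $1/h$ a positive integer. For
$\beta\in[0,1]$ and $j\in\{0,\dots,q\}$, with $\beta\le1-h$ if $j\ge1$, let
$\Hyp(\beta,j,\delta)$ be the following statement: there are $C\ge1$, $D$, and a
power of two $p$ such that every $D$-admissible tuple with $T\neq0$ satisfies
\begin{equation}\label{eq:H}
  \pE\,T(z_1,\dots,z_q)\le C R^{\delta}\,\reg T^{1-\beta}\fro T^{\beta}
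  \prod_{a\le j}\Big(r_a^{h/4}[z_a]_{\beta+h,p}\Big)\prod_{a>j}[z_a]_{\beta,p}.
\end{equation}

\begin{lemma}\label{lem:base}
  $\Hyp(1,0,\delta)$ holds for every $\delta>0$.
\end{lemma}

\begin{proposition}\label{prop:leg}
  Let $0\le\beta\le1-h$, $1\le j\le q$, and $\delta'>\delta\ge h/4$. Then
  $\Hyp(\beta,j,\delta)$ implies $\Hyp(\beta,j-1,\delta')$.
\end{proposition}

Both proofs are in Appendix~\ref{app:tensor}. The idea behind
Proposition~\ref{prop:leg} is to set $z_j$ aside and study the vector $g$ with
which $T$ pairs it. Take the projection $\Pi$ that attains $[g]_{\beta+h,t}$.
Apply \eqref{eq:H} to $T^{\otimes t}$ with its $j$-th leg restricted by $\Pi$,
and put $\Pi g^{\otimes t}$ on that leg. The restriction shrinks the Frobenius
norm by enough to offset the powers of $\rank\Pi$. The outcome is an inequality
$[g]_{\beta+h,t}^2\le X\,[g]_{\beta+h,tp}$, where $X$ is the bound we want. Each
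use of it halves the logarithm of the gap to $X$, so a constant number of uses
turns a crude bound into a nearly sharp one.

\subsection{Proof of Theorem~\ref{thm:tensor}}

Choose $h\le\delta$. By \eqref{eq:fro-reg},
$\fro T^h\le\reg T^h\prod_ar_a^{h/4}$. Hence $\Hyp(\beta+h,0,\delta_0)$ implies
$\Hyp(\beta,q,\delta_0)$ for every $\delta_0$. If $\delta_0\ge h/4$, then $q$
applications of Proposition~\ref{prop:leg} give $\Hyp(\beta,0,\delta_0+h^2/2)$.
Start from $\Hyp(1,0,h/4)$, which is Lemma~\ref{lem:base}, and repeat this $1/h$
times. We obtain $\Hyp(0,0,3h/4)$, which implies the theorem.\qed

\subsection{Two consequences}

The first consequence is not needed for $\alg$, but it shows how the theorem is
used.

\begin{corollary}\label{cor:2toq}
  For every even $q$ and every $\gamma>0$, the norm $\norm A_{2\to q}$ of a
  matrix $A\in\R^{n\times d}$ can be approximated within a factor
  $O(d^\gamma)$ in polynomial time.
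\end{corollary}
\begin{proof}
  Let $T=\sum_ia_i^{\otimes q}$, where the $a_i$ are the rows of $A$. H\"older's
  inequality and Lemma~\ref{lem:mult} give
  $\inj{T^{\otimes t}}\le\norm{A^{\otimes t}}_{2\to q}^q\le\norm A_{2\to q}^{qt}$.
  Take $C,p,D$ from Theorem~\ref{thm:tensor} with $\delta=\gamma$. The maximum of
  $\pE\norm{Av}_q^q$ over degree-$D$ pseudo-expectations with
  $\pE\norm v^{2t}\le1$ for $t\le D/2$ then lies between $\norm A_{2\to q}^q$
  and $Cd^{q\gamma}\norm A_{2\to q}^q$.
\end{proof}

The second is the certificate behind $\alg$. Its proof, in
Appendix~\ref{app:certificate}, applies Theorem~\ref{thm:tensor} to the
multilinear form $\tr(\diag(f_1)\Gamma\cdots\diag(f_q)\Gamma)$.

\begin{lemma}\label{lem:certificate}
  For every $\gamma>0$ there are $C$ and $D$ with the following property. Let
  $b_1,\dots,b_n\in\R^d$, and suppose that
  $(\frac1n\ip{b_i}{b_j})_{i,j}=\Gamma+\Delta$ for symmetric matrices $\Gamma$
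  and $\Delta$. Then for all $s\ge1$, $\pE\in\cK(D,s)$ and $\norm A\le1$,
  \[
    \frac1n\sum_{i=1}^n\pE\,w_i\ip{b_i}{Av}^2
    \le\norm\Delta+Cn^\gamma\sqrt s\,\hyp\Gamma .
  \]
\end{lemma}

\section{Performance of \texorpdfstring{$\alg$}{ALG} for moment bounded data}
\label{sec:performance}

To use Lemma~\ref{lem:certificate} we need to split the Gram matrix of a
heavy-tailed sample. The next lemma does so using four moments and nothing else
about the distribution. We prove it in Appendix~\ref{app:gram}.

\begin{lemma}\label{lem:gram}
  Let $b_1,\dots,b_n$ be i.i.d.\ with $\norm{b_i}\le\rho$ and
  $\E\ip{b_i}v^4\le\mu^4\norm v^4$ for all $v$. With probability at least
  $1-4n^{-4}$, we have $(\ip{b_i}{b_j})_{i,j}=\Gamma+\Delta$ for symmetric
  matrices satisfying
  \[
    \norm\Delta\le L\rho^2
    \qquad\text{and}\qquad
    \hyp\Gamma\le CL^{3/2}\big(\mu\rho\,n^{1/4}+\mu^2n^{1/2}\big),
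  \]
  where $C$ is an absolute constant.
\end{lemma}

We apply this separately to each shell of points with
$\norm{\Sigma^{-1/2}Z_i}^2\approx\ell d$. Such a shell has total covariance of
order at most $\ell^{1-k/2}$. Lemmas~\ref{lem:certificate} and~\ref{lem:gram}
bound its score by roughly $\sqrt\eps+\sqrt\xi\,\ell^{1-k/8}$. Taking the better
of the two bounds in the worst shell gives $\sqrt\eps+\xi^\kappa$. With
\[
  \nu:=\sqrt{dL/n}\qquad\text{and}\qquad\tau:=d/\nu=\nu n/L,
\]
this leads to the following lemma, proved in Appendix~\ref{app:goodness}.

\begin{lemma}\label{lem:goodness}
  Let $P$ satisfy Definition~\ref{def:moment} with $k\ge4$, and let $\gamma>0$.
  There are $D=D(\gamma)$ and $C=C(k,m_k,\gamma)\ge1$ such that the following
  holds whenever $\nu\le1$ and $1/n\le\eps\le1$. Set
  \begin{equation}\label{eq:theta}
    \theta=C\big(\nu+n^\gamma(\sqrt\eps+\xi^\kappa)\big).
  \end{equation}
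  With probability at least $1-3e^{-\eps n}$, one can replace at most $16\eps n$
  of the points $\Sigma^{-1/2}Z_i$ by zero so that the resulting dataset is
  $(D,17\eps n,\tau,\theta)$-good.
\end{lemma}

\begin{corollary}\label{cor:main}
  Let $P$ satisfy Definition~\ref{def:moment} with $k\ge4$, let $\gamma>0$ and
  $\eps\ge1/n$, and let $D$ and $\theta$ be as in Lemma~\ref{lem:goodness}.
  Suppose $\theta\le1/20$. With probability at least $1-3e^{-\eps n}$, for every
  $\eps$-contamination $\cX$ of $\cZ$, the call
  $\alg(\cX,D,17\eps n,\tau,\theta)$ uses $n^{O_\gamma(1)}$ arithmetic operations
  and returns $\hS$ with $\err(\hS,\Sigma)\le13\theta$.
\end{corollary}
\begin{proof}
  The condition $\theta\le1/20$ forces $\nu\le1$, $\eps\le1$ and $d\le n$. After
  whitening, $\cX$ differs from the good dataset of Lemma~\ref{lem:goodness} in
  at most $17\eps n$ points. Apply Theorem~\ref{thm:filter}.
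\end{proof}

This is the bound \eqref{eq:rate}. To deduce
Theorem~\ref{thm:informal-breakdown}, we may assume $\eps\ge d^{-(1+\gamma)/2}$,
since raising $\eps$ to this value adds only $O(d)$ samples. Take
$n=\lceil C'(d\log d+\eps^2d^{2+\gamma})\rceil$ for a large constant $C'$. Then
$\xi\le d^{-\gamma/2}$, $n\le d^3$ and $\eps n\to\infty$. Corollary~\ref{cor:main}
with $\gamma/40$ in place of $\gamma$ gives the claim for large $d$.

The proofs never use that $P$ has mean zero, as long as $\Sigma$ denotes its
second-moment matrix. So if the mean is unknown and the centered distribution is
moment bounded, we may run $\alg$ on the vectors $(1,x_i)$, whose uncontaminated
law is moment bounded by $2m_k$. Write the output in block form, and suppose its
error is $\alpha\le1/2$. Changing coordinates to $(1,\Sigma^{-1/2}(Z-\E Z))$ shows
that $\hS_{21}/\hS_{11}$ estimates the mean within $2\alpha$ in Mahalanobis norm.
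The Schur complement of $\hS_{11}$ estimates the covariance with error at most
$\alpha$.

\section{A lower bound for low-degree tests}\label{sec:lower}

\begin{proposition}\label{prop:lower}
  Let $k\ge4$ and $D\ge1$, and suppose
  $\max\{\sqrt\eps,\sqrt{d/n}\}\le\xi^\kappa\le1$. There are a distribution
  $P_0$ and, for each unit vector $v\in\R^d$, distributions $P_v$ and $Q_v$ such
  that:
  \begin{enumerate}
    \item $P_0$ and $P_v$ have mean zero and are $k$-th moment bounded by
          $2\sqrt k$, and $Q_v$ is within total variation distance $\eps/2$ of
          $P_v$.
    \item No matrix has error less than $\xi^\kappa/(12\sqrt D)$ with respect to
          both the covariance of $P_0$ and the covariance of $P_v$.
    \item If $v$ is uniform on the sphere, every polynomial $f$ of degree at most
          $D$ in the $n$ samples satisfies
          $|\E_v\E_{Q_v^{\otimes n}}f|\le\frac32(\E_{P_0^{\otimes n}}f^2)^{1/2}$.
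  \end{enumerate}
\end{proposition}

By the first item and a Chernoff bound, a sample from $Q_v$ is an
$\eps$-contamination of a sample from $P_v$, except with probability
$e^{-\eps n/6}$. By the second, an estimator with error below
$\xi^\kappa/(12\sqrt D)$ would tell such a sample apart from a sample from $P_0$.
By the third, the mean of a degree-$D$ polynomial differs between the two cases
by at most $3/2$ of its standard deviation under $P_0$. With $D$ polylogarithmic
in $n$, this is the usual low-degree evidence of hardness; it is not a lower
bound against all algorithms. The proof is in Appendix~\ref{app:lower}. For $k<8$
it places all the contamination inside a rare subpopulation of large norm.

\begin{thebibliography}{30}

\bibitem[Abdalla and Zhivotovskiy(2022)]{AbdallaZh22}
P.~Abdalla and N.~Zhivotovskiy.
\newblock Covariance estimation: Optimal dimension-free guarantees for adversarial corruption and heavy tails.
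\newblock \emph{arXiv:2205.08494}, 2022.

\bibitem[Barak et~al.(2012)]{BarakBrHaKeStZh12}
B.~Barak, F.~Brand\~ao, A.~Harrow, J.~Kelner, D.~Steurer, and Y.~Zhou.
\newblock Hypercontractivity, sum-of-squares proofs, and their applications.
\newblock In \emph{STOC}, 2012.

\bibitem[Beckner(1975)]{Beckner75}
W.~Beckner.
\newblock Inequalities in {F}ourier analysis.
\newblock \emph{Annals of Mathematics}, 102, 1975.

\bibitem[Cherapanamjeri et~al.(2020)]{CherapanamjeriHoKaRaTr20}
Y.~Cherapanamjeri, S.~B. Hopkins, T.~Kathuria, P.~Raghavendra, and N.~Tripuraneni.
\newblock Algorithms for heavy-tailed statistics: Regression, covariance estimation, and beyond.
\newblock In \emph{STOC}, 2020.

\bibitem[Diakonikolas and Kane(2023)]{DiakonikolasKa23}
I.~Diakonikolas and D.~M. Kane.
\newblock \emph{Algorithmic High-Dimensional Robust Statistics}.
\newblock Cambridge University Press, 2023.

\bibitem[Diakonikolas et~al.(2016)]{DiakonikolasKaKaLiMoSt16}
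I.~Diakonikolas, G.~Kamath, D.~M. Kane, J.~Li, A.~Moitra, and A.~Stewart.
\newblock Robust estimators in high dimensions without the computational intractability.
\newblock In \emph{FOCS}, 2016.

\bibitem[Diakonikolas et~al.(2017)]{DiakonikolasKaSt17}
I.~Diakonikolas, D.~M. Kane, and A.~Stewart.
\newblock Statistical query lower bounds for robust estimation of high-dimensional {G}aussians and {G}aussian mixtures.
\newblock In \emph{FOCS}, 2017.

\bibitem[Diakonikolas et~al.(2020)]{DiakonikolasKaPe20}
I.~Diakonikolas, D.~M. Kane, and A.~Pensia.
\newblock Outlier robust mean estimation with subgaussian rates via stability.
\newblock In \emph{NeurIPS}, 2020.

\bibitem[Diakonikolas et~al.(2024{a})]{DiakonikolasHoPeTi24a}
I.~Diakonikolas, S.~B. Hopkins, A.~Pensia, and S.~Tiegel.
\newblock {SoS} certifiability of subgaussian distributions and its algorithmic applications.
\newblock \emph{arXiv:2410.21194}, 2024a.

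\bibitem[Diakonikolas et~al.(2024{b})]{DiakonikolasHoPeTi24b}
I.~Diakonikolas, S.~B. Hopkins, A.~Pensia, and S.~Tiegel.
\newblock {SoS} certificates for sparse singular values and their applications: Robust statistics, subspace distortion, and more.
\newblock \emph{arXiv:2412.21203}, 2024b.

\bibitem[Duchi et~al.(2025)]{DuchiHaKu25}
J.~Duchi, S.~Haque, and R.~Kuditipudi.
\newblock A fast and slightly robust covariance estimator.
\newblock arXiv preprint, February 2025.

\bibitem[Gu\'edon et~al.(2017)]{GuedonLiPaTo17}
O.~Gu\'edon, A.~E. Litvak, A.~Pajor, and N.~Tomczak-Jaegermann.
\newblock On the interval of fluctuation of the singular values of random matrices.
\newblock \emph{Journal of the European Mathematical Society}, 19, 2017.

\bibitem[Harrow et~al.(2019)]{HarrowNaWu19}
A.~W. Harrow, A.~Natarajan, and X.~Wu.
\newblock Limitations of semidefinite programs for separable states and entangled games.
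\newblock \emph{Communications in Mathematical Physics}, 366, 2019.

\bibitem[Hayden and Winter(2008)]{HaydenWi08}
P.~Hayden and A.~Winter.
\newblock Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$.
\newblock \emph{Communications in Mathematical Physics}, 284, 2008.

\bibitem[Hopkins and Li(2019)]{HopkinsLi19}
S.~B. Hopkins and J.~Li.
\newblock How hard is robust mean estimation?
\newblock In \emph{COLT}, 2019.

\bibitem[Hopkins and Tiegel(2026)]{HopkinsTi26}
S.~B. Hopkins and S.~Tiegel.
\newblock Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications.
\newblock \emph{arXiv:2605.25303}, 2026.

\bibitem[Kothari et~al.(2018)]{KothariStSt18}
P.~K. Kothari, J.~Steinhardt, and D.~Steurer.
\newblock Robust moment estimation and improved clustering via sum of squares.
\newblock In \emph{STOC}, 2018.

\bibitem[Lai et~al.(2016)]{LaiRaVe16}
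K.~A. Lai, A.~B. Rao, and S.~Vempala.
\newblock Agnostic estimation of mean and covariance.
\newblock In \emph{FOCS}, 2016.

\bibitem[Mao and Wein(2021)]{MaoWe21}
C.~Mao and A.~S. Wein.
\newblock Optimal spectral recovery of a planted vector in a subspace.
\newblock \emph{arXiv:2105.15081}, 2021.

\bibitem[Maurer(2003)]{Maurer03}
A.~Maurer.
\newblock A bound on the deviation probability for sums of non-negative random variables.
\newblock \emph{Journal of Inequalities in Pure and Applied Mathematics}, 4, 2003.

\bibitem[Mendelson and Zhivotovskiy(2020)]{MendelsonZh20}
S.~Mendelson and N.~Zhivotovskiy.
\newblock Robust covariance estimation under ${L}_4$--${L}_2$ norm equivalence.
\newblock \emph{Annals of Statistics}, 48, 2020.

\bibitem[Oliveira and Rico(2022)]{OliveiraRi22}
R.~I. Oliveira and Z.~F. Rico.
\newblock Improved covariance estimation: Optimal robustness and sub-{G}aussian guarantees under heavy tails.
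\newblock \emph{arXiv:2209.13485}, 2022.

\bibitem[Storozhenko(2026)]{Storozhenko26}
A.~Storozhenko.
\newblock On the {SoS} certifiability of log-concave distributions.
\newblock \emph{arXiv:2609.30105}, 2026.

\bibitem[Talagrand(1995)]{Talagrand95}
M.~Talagrand.
\newblock Concentration of measure and isoperimetric inequalities in product spaces.
\newblock \emph{Publications Math\'ematiques de l'IH\'ES}, 81, 1995.

\bibitem[Tikhomirov(2018)]{Tikhomirov18}
K.~Tikhomirov.
\newblock Sample covariance matrices of heavy-tailed distributions.
\newblock \emph{International Mathematics Research Notices}, 2018.

\bibitem[Tropp(2012)]{Tropp12}
J.~A. Tropp.
\newblock User-friendly tail bounds for sums of random matrices.
\newblock \emph{Foundations of Computational Mathematics}, 12, 2012.

\bibitem[Vershynin(2012)]{Vershynin12}
R.~Vershynin.
\newblock Introduction to the non-asymptotic analysis of random matrices.
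\newblock In \emph{Compressed Sensing: Theory and Applications}. Cambridge University Press, 2012.

\end{thebibliography}

\appendix

\section{Helper lemmas}

\subsection{Basic lemmas}

\begin{lemma}[H\"older]\label{lem:holder}
  Let $Q\ge\max\{q,2\}$ be a power of two, and let $\pE$ have degree at least
  $Q\max_a\deg f_a$. Then
  $|\pE f_1\cdots f_q|\le\prod_a(\pE f_a^Q)^{1/Q}$.
\end{lemma}
\begin{proof}
  Pad with factors equal to $1$ so that $q=Q$. The case $Q=2$ is
  Cauchy--Schwarz. In general, apply Cauchy--Schwarz to the two halves of the
  product, and then the case $Q/2$ to the polynomials $f_a^2$ in each half.
\end{proof}

\begin{lemma}[Multiplicativity; see \citealp{Beckner75}]\label{lem:mult}
  If $1\le p\le q<\infty$, then
  $\norm{A\otimes B}_{p\to q}\le\norm A_{p\to q}\norm B_{p\to q}$.
\end{lemma}
\begin{proof}
  The operator $A\otimes B$ sends a matrix $F$ to $AG$, where $G=FB^T$. Using
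  entrywise norms, and Minkowski's inequality in the second step,
  \[
    \norm{AG}_q\le\norm A_{p\to q}\Big(\sum_j\norm{G_{\cdot j}}_p^q\Big)^{1/q}
    \le\norm A_{p\to q}\Big(\sum_i\norm{G_{i\cdot}}_q^p\Big)^{1/p}
    \le\norm A_{p\to q}\norm B_{p\to q}\norm F_p.\qedhere
  \]
\end{proof}

\begin{lemma}[{\citealp[Lemmas 5.2 and 5.4]{Vershynin12}}]\label{lem:net}
  There is a set $\mathcal V$ of at most $9^d$ unit vectors in $\R^d$ such that
  $\norm M\le2\max_{v\in\mathcal V}|v^TMv|$ for every symmetric matrix $M$.
\end{lemma}

\subsection{Concentration lemmas}

\begin{lemma}[Matrix Bernstein; \citealp{Tropp12}]\label{lem:bernstein}
  Let $b,b_1,\dots,b_n$ be i.i.d.\ in $\R^d$ with $d\le n$ and
  $\norm b\le\rho$, and let $V=\big\|\E[\norm b^2bb^T]\big\|$. With probability
  at least $1-2n^{-4}$,
  \[
    \Big\|\frac1n\sum_ib_ib_i^T-\E bb^T\Big\|\le\sqrt{2VL/n}+\rho^2L/n .
  \]
  Since $V\le\rho^2\norm{\E bb^T}$, this implies
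  $\norm{\frac1n\sum_ib_ib_i^T}\le2\norm{\E bb^T}+2\rho^2L/n$.
\end{lemma}

\begin{lemma}[\citealp{Maurer03}]\label{lem:maurer}
  If $\chi_1,\dots,\chi_n\ge0$ are i.i.d.\ and $u>0$, then
  $\P(\frac1n\sum_i\chi_i\le\E\chi_1-u)\le\exp(-nu^2/(2\E\chi_1^2))$.
\end{lemma}

\begin{lemma}[Convex distance inequality; \citealp{Talagrand95}]\label{lem:talagrand}
  Let $Y=(Y_1,\dots,Y_n)$ have independent coordinates, and let $\cA$ be a
  measurable set with $\P(Y\in\cA)\ge1/2$. With probability at least $1-2e^{-t}$,
  the convex hull of the vectors $(\one\{Y_i\ne y_i\})_{i\le n}$, $y\in\cA$,
  contains a vector $\omega$ with $\norm\omega^2\le4t$.
\end{lemma}

\section{Proofs for Section~\ref{sec:tensor}}\label{app:tensor}

In the first two proofs, $Q$ is the least power of two that is at least $q$. In
each of them, every polynomial to which we apply $\pE$ has degree at most $e$
times a constant that does not depend on the tuple. We take the admissibility
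constant in the conclusion to be larger than this constant.

\subsection{Proof of Lemma~\ref{lem:base}}

Let $p=Q/2$. Let $z_a'$ be $z_a$ in a second copy of the variables, and let
$\pE_2=\pE\otimes\pE$. This is a pseudo-expectation of the same degree as $\pE$,
because its moment matrix is a principal submatrix of the Kronecker square of the
moment matrix of $\pE$. By Lemma~\ref{lem:holder},
\[
  \fro{\pE\,z_1\otimes\cdots\otimes z_q}^2=\pE_2\prod_a\ip{z_a}{z_a'}
  \le\prod_a\big(\pE_2\ip{z_a}{z_a'}^{2p}\big)^{1/(2p)} .
\]
Fix $a$, and let $\lambda_1\ge\lambda_2\ge\cdots\ge0$ be the eigenvalues of
$\pE\,z_a^{\otimes p}(z_a^{\otimes p})^T$. By definition,
$i\lambda_i\le\lambda_1+\dots+\lambda_i\le\sqrt i\,[z_a]_{1,p}^{2p}$. Therefore
\[
  \pE_2\ip{z_a}{z_a'}^{2p}=\sum_i\lambda_i^2\le(1+p\log r_a)\,[z_a]_{1,p}^{4p}.
\]
Since $\pE\,T(z_1,\dots,z_q)\le\fro T\fro{\pE\,z_1\otimes\cdots\otimes z_q}$, we
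get
\[
  \pE\,T(z_1,\dots,z_q)\le\fro T\prod_a(1+p\log r_a)^{1/(4p)}[z_a]_{1,p}.
\]
The logarithmic factors multiply to at most $CR^\delta$.\qed

\subsection{Proof of Proposition~\ref{prop:leg}}

Let $C$, $D$ and $p$ be the constants in $\Hyp(\beta,j,\delta)$. Choose an integer
$J\ge1$ with $\delta+2^{-J}\le\delta'$, and set $p'=Qp^J$. We prove
$\Hyp(\beta,j-1,\delta')$ with $p'$ in place of $p$. Fix an admissible tuple, and
define
\[
  B=\reg T,\qquad
  N_a=\begin{cases}r_a^{h/4}[z_a]_{\beta+h,p'}&a<j,\\
  [z_a]_{\beta,p'}&a>j,\end{cases}
  \qquad
  F=B^{1-\beta}\prod_{a\ne j}r_a^\delta N_a .
\]

\paragraph{Step 1: splitting the leg.}
View $T$ as a linear map from $\bigotimes_{a\ne j}E_a$ to $E_j$, and let
$y=\bigotimes_{a\ne j}z_a$. Take an orthonormal basis of $E_j$ made of left
singular vectors of $T$, in decreasing order of singular value. The $i$-th
singular value is at most $\fro T/\sqrt i$. Group the basis vectors into blocks
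with indices in $[2^l,2^{l+1})$ for $l=0,1,\dots$. There are at most
$1+\log_2R$ blocks.

Fix a block. Let $\Pi_0$ be the projection onto it, let $r\le2^l$ be its
dimension, and let $\sigma=2^{-l/2}\fro T$. Using \eqref{eq:fro-reg} for the last
inequality,
\begin{equation}\label{eq:block}
  \norm{\Pi_0T}\le\sigma,\qquad\sigma\sqrt r\le\fro T,\qquad\sigma\le BR^{1/4}.
\end{equation}
Let $g=\Pi_0Ty$, a polynomial with values in the $r$-dimensional range of $\Pi_0$.
Then $\pE\,T(z_1,\dots,z_q)$ is the sum over blocks of $\pE\ip{\Pi_0z_j}{g}$.
Define
\[
  \mu_t=[g]_{\beta+h,t}\qquad\text{and}\qquad X=C\,r^{\delta-h/4}\sigma^\beta F .
\]

\paragraph{Step 2: a self-improving inequality.}
We claim that
\begin{equation}\label{eq:self}
  \mu_t^2\le X\mu_{tp}\qquad\text{for }t\in\{1,p,\dots,p^{J-1}\}.
\end{equation}
We may assume $\mu_t>0$. Let $\Pi$ attain the maximum that defines $\mu_t$, and
let $r'\le r^t$ be its rank. Consider the tensor $T'=\Pi\,(\Pi_0T)^{\otimes t}$,
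whose $j$-th leg is the range of $\Pi$ and whose other legs are $E_a^{\otimes t}$.
It satisfies $\reg{T'}\le B^t$. As a linear map it has rank at most $r'$ and norm
at most $\sigma^t$, so $\fro{T'}\le\sigma^t\sqrt{r'}$.

Put $z_j'=\Pi g^{\otimes t}$, and $z_a'=z_a^{\otimes t}$ for $a\ne j$. Since
$T'y^{\otimes t}=\Pi g^{\otimes t}$,
\[
  \pE\,T'(z_1',\dots,z_q')=\pE\norm{\Pi g^{\otimes t}}^2=\mu_t^{2t}\,(r')^{(\beta+h)/2}.
\]
Now apply \eqref{eq:H} to $T'$ and the $z_a'$. By \eqref{eq:facts},
$[z_j']_{\beta+h,p}\le\mu_{tp}^t$. Also by \eqref{eq:facts} and $tp\le p'$, each
leg $a\ne j$ contributes a factor of at most $(r_a^\delta N_a)^t$, including its
share of the dimension term. Thus
\[
  \mu_t^{2t}\,(r')^{(\beta+h)/2}\le
  C\,(r')^{\delta}\,\big(\sigma^t\sqrt{r'}\big)^{\beta}\,(r')^{h/4}\,\mu_{tp}^t\,F^t .
\]
After dividing, the power of $r'$ that remains is $\delta-h/4\ge0$. Using
$r'\le r^t$ and $C\ge1$, and taking $t$-th roots, gives \eqref{eq:self}.

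\paragraph{Step 3: a crude bound.}
Let $t=p^J$. The map $(\Pi_0T)^{\otimes t}$ has norm at most $\sigma^t$, and
$\pE\,y^{\otimes t}(y^{\otimes t})^T\succeq0$. Hence
$\pE\norm g^{2t}\le\sigma^{2t}\,\pE\prod_{a\ne j}\norm{z_a}^{2t}$.
Lemma~\ref{lem:holder} and \eqref{eq:facts} now give
\[
  \mu_t\le[g]_{0,t}\le\sigma\prod_{a\ne j}[z_a]_{0,p'}\le\sigma R^{1/4}\prod_{a\ne j}N_a .
\]
By \eqref{eq:block}, $\sigma\le\sigma^\beta B^{1-\beta}R^{1/4}$. Since $C\ge1$ and
$\delta\ge h/4$, we conclude that $\mu_{p^J}\le R^{1/2}X$.

\paragraph{Step 4: conclusion.}
Applying \eqref{eq:self} $J$ times and then Step~3,
\[
  \mu_1\le X^{1-2^{-J}}\mu_{p^J}^{2^{-J}}\le R^{2^{-J-1}}X .
\]
By Cauchy--Schwarz and \eqref{eq:facts}, applied in the range of $\Pi_0$,
\begin{align*}
  \pE\ip{\Pi_0z_j}{g}\le[\Pi_0z_j]_{0,1}\,[g]_{0,1}
  &\le r^{\beta/4}[z_j]_{\beta,p'}\cdot r^{(\beta+h)/4}\mu_1\\
  &\le C\,R^{2^{-J-1}}\,r^{\delta}\,(\sigma\sqrt r)^{\beta}\,[z_j]_{\beta,p'}\,F .
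\end{align*}
Use $\sigma\sqrt r\le\fro T$ and $r\le r_j$, and sum over the blocks. Their number
is at most $C_JR^{2^{-J-1}}$ for a constant $C_J$. Therefore
\[
  \pE\,T(z_1,\dots,z_q)\le CC_J\,R^{\delta+2^{-J}}B^{1-\beta}\fro T^\beta\,
  [z_j]_{\beta,p'}\prod_{a\ne j}N_a ,
\]
which gives $\Hyp(\beta,j-1,\delta')$.\qed

\subsection{Proof of Lemma~\ref{lem:certificate}}\label{app:certificate}

Let $q\ge\max\{4,6/\gamma\}$ be a power of two. Define $T\in(\R^n)^{\otimes q}$ by
\[
  T(f_1,\dots,f_q)=\tr\big(\diag(f_1)\Gamma\cdots\diag(f_q)\Gamma\big).
\]
Its entries are $\Gamma_{i_1i_2}\Gamma_{i_2i_3}\cdots\Gamma_{i_qi_1}$, so
$T^{\otimes t}$ is the same construction applied to $\Gamma^{\otimes t}$. By
H\"older's inequality, $\norm{\diag(f)}_{4\to4/3}\le\norm f_2$. With
Lemma~\ref{lem:mult}, this shows that $\diag(f)\Gamma^{\otimes t}$ has norm at most
$\norm f_2\hyp\Gamma^t$ as an operator on $\ell_{4/3}$. The trace of an
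$n^t\times n^t$ matrix is at most $n^t$ times its norm on $\ell_{4/3}$. Hence
$\reg T\le n\hyp\Gamma^q$.

Let $W=\diag(w)$ and $M=W\Gamma W$. Modulo the relations $w_i^2=w_i$, we have
$\tr M^q=T(w,\dots,w)$. For $D$ large enough, Theorem~\ref{thm:tensor} with
$\delta=\gamma/2$ gives
\begin{equation}\label{eq:trace}
  (\pE\tr M^q)^{1/q}\le C\,n^{\gamma/2+1/q}\sqrt s\,\hyp\Gamma .
\end{equation}

Let $y_i=\ip{b_i}{Av}/\sqrt n$ and $u_i=w_iy_i$. The quantity to bound is
$\vartheta:=\pE\norm u^2=\pE\ip uy$. We have
$\ip uy=\ip{n^{-1/2}\sum_iu_ib_i}{Av}$ and $\pE\norm{Av}^2\le1$, so by
Cauchy--Schwarz
\begin{equation}\label{eq:vartheta}
  \vartheta^2\le\pE\,u^T(\Gamma+\Delta)u\le\pE\,u^TMu+\norm\Delta\,\vartheta .
\end{equation}
Cauchy--Schwarz also gives $\pE\,u^TM^ju\le(\vartheta\,\pE\,u^TM^{2j}u)^{1/2}$ for
$j=1,2,4,\dots,q/4$, and
\[
  \pE\,u^TM^{q/2}u=\pE\ip{uu^T}{M^{q/2}}\le(\pE\norm u^4)^{1/2}(\pE\tr M^q)^{1/2}.
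\]
Let $\Lambda=\norm{\Gamma+\Delta}$. Modulo the relations, $1-w_iw_j$ equals its
own square, so $\pE\norm u^4\le\pE\norm y^4\le\Lambda^2\pE\norm v^4\le\Lambda^2$.
Chaining these inequalities,
\begin{equation}\label{eq:chain}
  \pE\,u^TMu\le\vartheta^{1-2/q}\Lambda^{2/q}(\pE\tr M^q)^{1/q}.
\end{equation}

If $\vartheta>\Lambda/n$, then \eqref{eq:trace}--\eqref{eq:chain} give
$\vartheta\le\norm\Delta+Cn^{\gamma/2+3/q}\sqrt s\,\hyp\Gamma$, which suffices.
Otherwise, the bound $\norm\Gamma\le\sqrt n\,\hyp\Gamma$ gives
$\vartheta\le\Lambda/n\le\norm\Delta+\hyp\Gamma$, which also suffices.\qed

\section{Proofs for Section~\ref{sec:performance}}

\subsection{Proof of Lemma~\ref{lem:gram}}\label{app:gram}

For $U\subseteq[n]$, let $v_U=\sum_{i\in U}b_i$. Consider the event that for every
nonempty $U$ and every integer $j\ge L|U|$,
\begin{equation}\label{eq:event}
  \#\big\{i\notin U:|\ip{b_i}{v_U}|>2\mu\norm{v_U}(n/j)^{1/4}\big\}<j .
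\end{equation}
Conditionally on $(b_i)_{i\in U}$, the indices $i\notin U$ are counted
independently, each with probability at most $j/(16n)$ by Markov's inequality. So
\eqref{eq:event} fails for a given pair $(U,j)$ with probability at most
$\binom nj(j/(16n))^j\le e^{-j}$. The total failure probability is at most
$\sum_{u\ge1}2n^ue^{-Lu}\le4n^{-4}$. The rest of the proof is deterministic on
this event.

\paragraph{The decomposition.}
Let $\lambda=2\mu\rho n^{1/4}$. Let $\Gamma$ keep the off-diagonal entries of the
Gram matrix that are at most $\lambda$ in absolute value, and let $\Delta$ keep
all other entries. By \eqref{eq:event} with $|U|=1$ and $j=L$, each column of
$\Delta$ has at most $L-1$ nonzero off-diagonal entries. All entries are at most
$\rho^2$ in absolute value and $\Delta$ is symmetric, so $\norm\Delta\le L\rho^2$.

\paragraph{Indicator vectors.}
Define
\[
  K=\max_{S,S'\ne\emptyset}\frac{|\one_S^T\Gamma\one_{S'}|}{(|S||S'|)^{3/4}}.
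\]
Let $|U|=u\ge1$. Then
$\norm{v_U}^2=\one_U^T(\Gamma+\Delta)\one_U\le(K+L\rho^2)u^{3/2}$. Let $X_U$
consist of $U$, the rows in which $\Delta$ has a nonzero entry in a column of $U$,
and the $Lu$ indices outside $U$ with the largest $|\ip{b_i}{v_U}|$ (all of them,
if there are fewer). Then $|X_U|\le2Lu$.

For $i\notin X_U$ we have $(\Gamma\one_U)_i=\ip{b_i}{v_U}$. By \eqref{eq:event},
the $j$-th largest absolute value among these is at most
$2\mu\norm{v_U}(n/j)^{1/4}$ for every $j\ge1$. Summing over $j\le|S|$ shows that
for every $S$,
\begin{equation}\label{eq:star}
  |\one_S^T\Gamma\one_U|\le|\one_{S\cap X_U}^T\Gamma\one_U|
  +3\mu n^{1/4}(K+L\rho^2)^{1/2}(|S|u)^{3/4}.
\end{equation}

Let $(S,S')$ attain $K$, with $s':=|S'|\le|S|$. Let $M=32L^2$ and
$u=\lceil s'/M\rceil$. Averaging over the subsets of $S'$ of size $u$, we find one
such subset $U$ with
$|\one_S^T\Gamma\one_U|\ge K\cdot\frac u{s'}(|S|s')^{3/4}$. Divide \eqref{eq:star}
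by $\frac u{s'}(|S|s')^{3/4}$, which is at least $u\sqrt{s'}$. There are two cases
for the first term on the right.
\begin{itemize}
  \item If $u=1$, it becomes at most $2L\lambda$, by the bound on the entries of
        $\Gamma$.
  \item If $u\ge2$, then $u\le2s'/M$. By the definition of $K$, it becomes at most
        \[
          \frac{K(2Lu^2)^{3/4}}{u\sqrt{s'}}=K(2L)^{3/4}\sqrt{u/s'}
          \le\frac{K(2L)^{3/4}}{4L}\le\frac K2 .
        \]
\end{itemize}
Since $s'/u\le M$, in both cases
\[
  K\le\frac K2+2L\lambda+3M^{1/4}\mu n^{1/4}(K+L\rho^2)^{1/2}.
\]
Solving for $K$ gives $K\le CL(\mu\rho n^{1/4}+\mu^2n^{1/2})$.

\paragraph{General vectors.}
Let $f\ge0$ have sorted entries $f_{(1)}\ge\dots\ge f_{(n)}$, and put
$f_{(n+1)}=0$. Then $f=\sum_j(f_{(j)}-f_{(j+1)})\one_{S_j}$ for sets with
$|S_j|=j$. By summation by parts and H\"older's inequality,
\[
  \sum_j(f_{(j)}-f_{(j+1)})\,j^{3/4}\le\sum_jf_{(j)}\,j^{-1/4}
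  \le(1+\log n)^{1/4}\norm f_{4/3}.
\]
Splitting arbitrary $f$ and $f'$ into positive and negative parts gives
\[
  |f^T\Gamma f'|\le4K(1+\log n)^{1/2}\norm f_{4/3}\norm{f'}_{4/3}.
\]
This is the claimed bound on $\hyp\Gamma$.\qed

\subsection{Proof of Lemma~\ref{lem:goodness}}\label{app:goodness}

Write $Y_i=\Sigma^{-1/2}Z_i$ and $m=m_k\ge1$. In this proof, $C$ denotes a constant
that depends only on $(k,m,\gamma)$ and may change from line to line. Let
\[
  \psi(\eta)=\sqrt\eta+(\eta d/\sqrt n)^\kappa,
\]
so that $\psi(\eps)=\sqrt\eps+\xi^\kappa$ and $\psi(u\eta)\le\sqrt u\,\psi(\eta)$
for $u\ge1$.

For $j\in\{4,k\}$, Minkowski's inequality gives $\E\norm{Y_1}^j\le m^jd^{j/2}$, so
\begin{equation}\label{eq:tail}
  \P(\norm{Y_1}^2>u)\le(m^2d/u)^{j/2}.
\end{equation}
Taking $j=4$ and $u=\tau$, and then using Cauchy--Schwarz,
\begin{equation}\label{eq:bias}
  \P(\norm{Y_1}^2>\tau)\le m^4\nu^2,\qquad
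  \E\big[Y_1Y_1^T\one\{\norm{Y_1}^2>\tau\}\big]\preceq m^4\nu I .
\end{equation}
We first prove a version of the lemma that holds with constant probability. The
sets $N$ and $H$ are as in Section~\ref{sec:good}.

\begin{lemma}\label{lem:constant}
  There are $D=D(\gamma)$ and $C_0=C_0(k,m,\gamma)$ such that, with probability at
  least $1/2$, all of the following hold.
  \begin{enumerate}
    \item[(i)] $\frac1n\sum_{i\in N}Y_iY_i^T\preceq(1+C_0\nu)I$.
    \item[(ii)] $|H|\le C_0\nu^2n$, and
          $\frac\tau n\sum_{i\in H}Y_iY_i^T/\norm{Y_i}^2\preceq C_0\nu I$.
    \item[(iii)] For all $s\ge1$, $\pE\in\cK(D,s)$ and $\norm A\le1$,
          \[
            \frac1n\sum_{i\in N}\pE\,w_i\ip{Y_i}{Av}^2\le C_0\big(\nu+n^{\gamma/2}\psi(s/n)\big).
          \]
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (i), apply Lemma~\ref{lem:bernstein} to $b_i=Y_i\one\{i\in N\}$, with
  $\rho^2=\tau$ and $V\le m^4d$. The bound on $|H|$ holds with probability at least
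  $9/10$ by \eqref{eq:bias} and Markov's inequality. For the rest of (ii), apply
  Lemma~\ref{lem:bernstein} to $b_i=\sqrt\tau\,Y_i\one\{i\in H\}/\norm{Y_i}$, which
  has $\E b_ib_i^T\preceq m^4\nu I$ by \eqref{eq:bias}.

  For (iii), let $\ell$ range over the powers of two in $[1,2\tau/d)$. Define the
  shells $I_1=\{i:\norm{Y_i}^2\le d\}$ and
  $I_\ell=\{i:\ell d/2<\norm{Y_i}^2\le\ell d\}$ for $\ell\ge2$. They cover $N$,
  there are at most $L$ of them, and $\sum_\ell\ell dL/n\le4\nu$. All terms in (iii)
  are nonnegative, so it suffices to bound the sum over $\ell$ of
  $\vartheta_\ell:=\frac1n\sum_{i\in I_\ell}\pE\,w_i\ip{Y_i}{Av}^2$.

  Fix $\ell$ and let $b_i=Y_i\one\{i\in I_\ell\}$. By \eqref{eq:tail},
  $\P(i\in I_\ell)\le C\ell^{-k/2}$. H\"older's inequality then gives, for every
  unit vector $x$,
  \[
    \E\ip{b_i}x^2\le C\ell^{1-k/2}\qquad\text{and}\qquad\E\ip{b_i}x^4\le C\ell^{2-k/2}.
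  \]
  Since $\pE(1-w_i)\ip{b_i}{Av}^2\ge0$, Lemma~\ref{lem:bernstein} gives
  \[
    \vartheta_\ell\le\Big\|\frac1n\sum_ib_ib_i^T\Big\|\le C\ell^{1-k/2}+2\ell dL/n .
  \]
  Next apply Lemma~\ref{lem:gram} with $\rho^2=\ell d$ and $\mu=C\ell^{1/2-k/8}$.
  Divide the resulting matrices by $n$, and apply Lemma~\ref{lem:certificate} with
  $\gamma/4$ in place of $\gamma$. Writing $\eta=s/n$ and $\zeta=\eta d/\sqrt n$,
  and using $\mu\le C$, we get
  \[
    \vartheta_\ell\le\ell dL/n+Cn^{\gamma/4}L^{3/2}\big(\sqrt\zeta\,\ell^{1-k/8}+\sqrt\eta\big).
  \]
  The events behind these two bounds do not depend on $s$, $\pE$ or $A$.

  It remains to check that
  $\min\{\ell^{1-k/2},\sqrt\zeta\,\ell^{1-k/8}\}\le\zeta^\kappa$. If $k\ge8$, the
  second term is at most $\sqrt\zeta$. If $k<8$, the first term decreases in $\ell$,
  the second increases, and both equal $\zeta^\kappa$ at $\ell=\zeta^{-4/(3k)}$.
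  Summing over the shells proves (iii). The total failure probability is at most
  $1/10+(6L+4)n^{-4}$, which is below $1/2$ because $n\ge L\ge4$.
\end{proof}

We now prove Lemma~\ref{lem:goodness}. Let $\cA$ be the set of datasets that
satisfy (i)--(iii), and apply Lemma~\ref{lem:talagrand} with $t=\eps n$. With
probability at least $1-2e^{-\eps n}$, there is a finitely supported distribution
over $y\in\cA$ such that the numbers $\omega_i=\P_y(y_i\ne Y_i)$ satisfy
$\sum_i\omega_i^2\le4\eps n$. Let $K=\{i:\omega_i\le1/2\}$, which omits at most
$16\eps n$ indices. Let $\cY$ be the dataset $(Y_i\one\{i\in K\})_{i\le n}$, and let
$s=17\eps n$.

\paragraph{Spread and certifiable resilience.}
Each of (i)--(iii) is a family of inequalities $\sum_if_i(y_i)\le a$, where
$f_i\ge0$ and $f_i(0)=0$. Averaging such an inequality over $y$ gives
\begin{equation}\label{eq:average}
  \sum_i(1-\omega_i)f_i(Y_i)\le a .
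\end{equation}
So $\cY$ satisfies (i)--(iii) with the right sides doubled. If the constant in
\eqref{eq:theta} is large enough, $\cY$ is therefore spread and certifiably
resilient.

\paragraph{Stability, upper bound.}
Let $b_i=Y_i\one\{\norm{Y_i}^2\le\tau\}$ and fix a unit vector $x$. By
\eqref{eq:average} applied to (i),
\[
  \frac1n\sum_{i\in K}\ip{b_i}x^2\le1+C_0\nu+
  \int_0^1\frac1n\sum_{i\in K:\ \omega_i>\lambda}\ip{b_i}x^2\,d\lambda .
\]
The inner sum has at most $4\eps n/\lambda^2$ terms. Apply the doubled form of
(iii) with this budget, taking $\pE$ to be evaluation at the indicator of these
terms and $x$. This bounds the integrand by
$2C_0(\nu+2n^{\gamma/2}\psi(\eps)/\lambda)$. For $\lambda\le1/n$ we use instead the
bound $2(1+C_0\nu)$ from the doubled form of (i). Altogether,
\begin{equation}\label{eq:upper}
  \frac1n\sum_{i\in K}\ip{b_i}x^2\le1+C\big(\nu+n^\gamma\psi(\eps)\big).
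\end{equation}

\paragraph{Stability, lower bound.}
Let $M=(\eps+\nu^2)^{-1/2}$ and $\chi_i(x)=\min\{\ip{b_i}x^2,M\}$. Then
$\E\chi_i(x)^2\le m^4$. By \eqref{eq:bias} and the inequality
$u-\min\{u,M\}\le u^2/M$, we also have $\E\chi_i(x)\ge1-m^4\nu-m^4/M$. Let
$\mathcal V$ be the net of Lemma~\ref{lem:net}. By Lemma~\ref{lem:maurer} and a
union bound, with probability at least $1-e^{-\eps n}$,
\[
  \frac1n\sum_{i=1}^n\chi_i(x)\ge1-C(\nu+\sqrt\eps)\qquad\text{for all }x\in\mathcal V .
\]
Let $c$ be weights as in Definition~\ref{def:stable} for $\cY$, and let $S_c$ be the
weighted sum in that definition. Counting the zeroed points, the total weight
removed is at most $16\eps n+2s+2C_0\nu^2n\le C(\eps+\nu^2)n$. Since
$0\le\chi_i\le M$, for all $x\in\mathcal V$ we get
\[
  x^TS_cx\ge\frac1n\sum_{i=1}^n\chi_i(x)-C(\eps+\nu^2)M\ge1-C(\nu+\sqrt\eps).
\]
Together with \eqref{eq:upper} and Lemma~\ref{lem:net}, this gives
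$\norm{S_c-I}\le\theta$. The total failure probability is at most
$3e^{-\eps n}$.\qed

\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

Set
\[
  (p,\Delta)=\begin{cases}
    \big(\xi^{2/3},\ \tfrac1{3\sqrt D}\big)&k<8,\\[2pt]
    \big(1,\ \tfrac{\sqrt\xi}{3\sqrt D}\big)&k\ge8,
  \end{cases}
  \qquad\ell=p^{-2/k},\qquad\eta=\frac{\eps}{2p}.
\]
Then $p\ell\Delta=\xi^\kappa/(3\sqrt D)$. Because $\kappa\ge1/3$, the hypothesis
gives $\eps\le\xi^{2\kappa}\le p$, and so $\eta\le1/2$.

Under each of our distributions, a sample is \emph{light} with probability $1-p$,
in which case it is $\mathsf N(0,I)$. Otherwise it is \emph{heavy} and equals
$\sqrt\ell\,G$, where $G$ has the law
\[
  \begin{array}{ll}
    \mathsf N(0,I)&\text{under }P_0,\\[2pt]
    \mathsf N(0,I-\Delta vv^T)&\text{under }P_v,\\[2pt]
    (1-\eta)\,\mathsf N(0,I-\Delta vv^T)+\eta\,\mathsf N\big(0,I+\tfrac{1-\eta}\eta\Delta vv^T\big)
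    &\text{under }Q_v.
  \end{array}
\]

\paragraph{Items 1 and 2.}
The total variation distance between $P_v$ and $Q_v$ is at most $p\eta=\eps/2$. The
covariances of $P_0$ and $P_v$ are $\Sigma_0=(1-p+p\ell)I$ and
$\Sigma_v=\Sigma_0-p\ell\Delta vv^T$, and both lie between $\frac23I$ and $2I$. Since
$p\ell^{k/2}=1$, the $k$-th absolute moment of $P_0$ or $P_v$ in a unit direction is
at most $2k^{k/2}$. This proves item~1. If a matrix had error less than $\alpha$ with
respect to both covariances, then $p\ell\Delta=\norm{\Sigma_0-\Sigma_v}<4\alpha$. This
proves item~2.

\paragraph{Item 3.}
Let $H_j$ be the orthonormal Hermite polynomials, and let $h_j=\E H_j(\ip Gv)$ under
$Q_v$. Under $\mathsf N(0,1+u)$, the odd $H_j$ have mean zero, and $H_{2j}$ has mean
$u^j\sqrt{(2j)!}/(2^jj!)$, which is at most $|u|^j$ in absolute value. Hence
$h_j=0$ for odd $j$ and for $j=2$, while
\[
  |h_{2j}|\le\Delta^j+\eta(\Delta/\eta)^j\le2\eta(\Delta/\eta)^j\qquad\text{for }j\ge2 .
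\]
Let $\zeta=\Delta^2D/(\eta^2d)$. For both choices of $(p,\Delta)$ we have
$\eta\zeta\sqrt{np}=2/9$. Also
\[
  \eta\sqrt{np}=\frac{n\xi}{2d\sqrt p}\ge\frac{n\,\xi^{2\kappa}}{2d}\ge\frac12,
\]
and so $\zeta\le1/2$.

Condition on which samples are heavy, and let $n'$ be their number. Under $P_0$, $f$
is then a polynomial of degree at most $D$ in independent standard Gaussians. For a
standard Gaussian vector $g$ and unit vectors $v,v'$, we have
$\E H_j(\ip gv)H_j(\ip g{v'})=\ip v{v'}^j$. Expanding in the Hermite basis, the
squared $L_2$ norm of the functional $f\mapsto\E_v\E_{Q_v^{\otimes n}}f$ on such
polynomials is therefore
\[
  \sum_{\alpha\in\{0,1,\dots\}^{n'},\ |\alpha|\le D}
  \E\ip v{v'}^{|\alpha|}\prod_{i}h_{\alpha_i}^2 ,
\]
where $v'$ is an independent copy of $v$. For $2j\le D$, we have
$\E\ip v{v'}^{2j}\le(D/d)^j$. So the sum is at most
\[
  \Big(1+\sum_{j\ge2}4\eta^2\zeta^j\Big)^{n'}\le(1+8\eta^2\zeta^2)^{n'} .
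\]
The set of heavy samples has the same law under $P_0$ and $Q_v$, with
$n'\sim\mathrm{Bin}(n,p)$. Averaging over it and using Cauchy--Schwarz,
\[
  \big(\E_v\E_{Q_v^{\otimes n}}f\big)^2\le(1+8p\eta^2\zeta^2)^n\,\E_{P_0^{\otimes n}}f^2
  \le e^{32/81}\,\E_{P_0^{\otimes n}}f^2 .
\]
Since $e^{32/81}<9/4$, item~3 follows.\qed

\end{document}
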